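\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\p}{\partial}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\coor}{\mathrm{coor}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[Quantization of Dual Pairs and Symplectic Groupoids]{Fedosov Quantization of Dual Pairs and Symplectic Groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every dual pair of Poisson manifolds can be quantized. If the two Poisson manifolds carry their Kontsevich star products, then the symplectic manifold between them has a star product for which the two projections deform to a homomorphism and an antihomomorphism with commuting images. There are no assumptions on the singularities of the Poisson structures or on the topology of the fibres. For a symplectic groupoid we also deform the multiplication and the unit. Thus every symplectic groupoid is the semiclassical limit of a bialgebroid.
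\end{abstract}

\maketitle

\section{Introduction}

A dual pair consists of a symplectic manifold $\Sigma$, Poisson manifolds $M_1,M_2$ with $\dim M_1+\dim M_2=\dim\Sigma$, and submersions
\[
 M_1\stackrel{s}{\longleftarrow}\Sigma\stackrel{t}{\longrightarrow}M_2
\]
such that $s$ is Poisson, $t$ is anti-Poisson, and $\{s^*f,t^*g\}=0$ for all functions $f,g$. Weinstein \cite{W1} introduced dual pairs as a classical model of two commuting subalgebras of an associative algebra. The source and target mappings of a symplectic groupoid \cite{Kar}, \cite{W2}, \cite{Z} form a dual pair, and so do the two legs of a Morita equivalence in the sense of Xu \cite{X1}. It is a basic question whether these objects really are classical limits. For a dual pair one asks for star products on $M_1$, $\Sigma$, $M_2$ and for deformations of $s^*$ and $t^*$ to a homomorphism and an antihomomorphism with commuting images. For a symplectic groupoid one asks in addition that the multiplication deform to a coproduct, so that the result is a bialgebroid, or quantum groupoid, in the sense of \cite{T}, \cite{Lu}, \cite{X3}.

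In the formal neighborhood of the unit space of a groupoid the picture is well understood. The left and right multiplication operators of a natural star product have as their symbols the source and target mappings of a formal symplectic groupoid \cite{K1}, see also \cite{CDF}, and the differential operators form a bialgebroid over the star algebra \cite{X3}. In \cite{K2} Karabegov obtained formal symplectic groupoids by Fedosov's method from torsion-free Poisson contravariant connections, and showed that such connections need not exist. Global results are known for special dual pairs. Xu \cite{X2} treated the momentum mapping and the quotient mapping of a Hamiltonian action, and Reshetikhin and Yakimov \cite{RY} treated Lagrangian fibrations. In general, an attempt to deform $s^*$ order by order meets obstructions in the second cohomology of the fibres of $t$. Bordemann \cite{Bo} related such obstructions, for Poisson mappings between symplectic manifolds, to the Atiyah--Molino class. Even when they vanish, this method does not identify the star product induced on $M_2$. The relation between Kontsevich's quantization and Morita equivalence was established in \cite{BDW}, \cite{BOW} for formal Poisson structures which vanish in order zero, that is, for formal deformations of the dual pair $M\leftarrow T^*M\to M$.

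In this paper we answer both questions affirmatively. We show that every dual pair can be quantized, with Kontsevich's star products on both $M_1$ and $M_2$ (Theorem \ref{T:pair}). If $s$ and $t$ are surjective and have connected fibres, the two quantized algebras are the commutants of each other. We then show that every symplectic groupoid can be quantized to a bialgebroid over Kontsevich's star algebra of its base (Theorem \ref{T:groupoid}). To our knowledge, neither statement was known for general Poisson manifolds.

We construct a Fedosov connection on the space of formal Lagrangian bisections of $\Sigma$ and prove that it descends to $\Sigma$. The bisections take over the r\^ole of the contravariant connection in \cite{K2}, and they always exist. We rely on the formality theorem \cite{Ko} and on its globalization by Cattaneo, Felder, and Tomassini \cite{CFT}. The idea of applying the formality morphism to families of Poisson structures with Hamiltonian curvature is due to \v Severa \cite{S1}, \cite{S2}, and gauge transformations by function-valued one-forms are used in \cite{BDW}. Lemma \ref{L:h} is a local form of the description of dual pairs by gauge transformations of Dirac structures \cite{FM}.

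\section{Kontsevich Star Products in Formal Coordinates}\label{S:kont}

Manifolds are assumed to be smooth, Hausdorff, and second countable. Star products are real, differential, and unital, with $[f,g]_\ast=\nu\{f,g\} \pmod{\nu^2}$. We write $X_f=\{f,\cdot\}$ and
\[
 \O=\R[[y^1,\ldots,y^n]],\qquad \A=\O[[\nu]],\qquad G=GL(n,\R).
\]
For a function-valued one-form $h$ we set $\frac12\{h,h\}(u,v)=\{h_u,h_v\}$, so that likewise $(h\ast h)(u,v)=[h_u,h_v]_\ast$.

Let $U=(U_k)$ be Kontsevich's $L_\infty$-morphism from polyvector fields to polydifferential operators on $\O$. The $m$-differential part of $U_k$ is a weighted sum over graphs with $k$ aerial vertices, $m$ ground vertices, and $2k+m-2$ edges, without loops or double edges. We use the following facts from \cite{Ko}.

\smallskip

(K1) The mapping $U_1$ is the identity on functions and vector fields. The morphism $U$ is $G$-equivariant, and for $k\ge2$ the mapping $U_k$ vanishes if one of its arguments is a linear vector field.

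(K2) The weight of a graph is the integral, over a configuration space of dimension $2k+m-2$, of a product of one-forms attached to the edges. By a dimension count it vanishes if $k\geq2$ and some aerial vertex meets at most one edge. For $m=2$ it is multiplicative with respect to the connected components of the aerial part of the graph, by Fubini's theorem.

\smallskip

A Poisson structure $\pi$ on $\O$ determines Kontsevich's star product $\ast$ on $\A$. For a function or a vector field $v$ we put
\[
 \hat v=\sum_{k\ge0}\frac{\nu^k}{k!}\,U_{k+1}(v,\pi,\ldots,\pi).
\]
This is, respectively, a function or a differential operator. By (K2), $\hat1=1$.

\begin{lemma}\label{L:split}
Let the variables be divided into two groups, and let $\pi=\pi'+\pi''$, where $\pi'$ involves only the first group, while $\pi''$ is constant and involves only the second. Then $\ast$ is the tensor product of the star product of $\pi'$ and the Moyal product of $\pi''$. If $H$ is a function of the second group of variables, then $\hat H=H$.
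\end{lemma}
\begin{proof}
In a graph contributing to $\ast$, a vertex carrying $\pi''$ receives no edges and sends its edges to the two ground vertices. The first claim follows from (K2). A graph contributing to $\hat H$ has no ground vertices. A vertex carrying $\pi''$ would have to send both of its edges to $H$, which is not allowed. If all the bivector vertices carry $\pi'$, then the vertex $H$ is isolated, and (K2) applies.
\end{proof}

We extend $U$ linearly over the differential forms on a parameter manifold, as in \cite{CFT}, \cite{S1}. On the classical side a Maurer--Cartan element is a triple $(\nu\pi,D,\Phi)$. It consists of a family of Poisson structures, a connection $D=d+A$ with values in formal vector fields, and a function-valued two-form, subject to
\[
 D\pi=0,\qquad D^2=\nu X_\Phi,\qquad D\Phi=0.
\]
On the quantum side it is a triple $(\ast,\hat D,F)$, where $\hat D$ is a connection acting by derivations of $\ast$, $\hat D^2=\ad F$, and $\hat DF=0$. The morphism $U$ takes $(\nu\pi,d+A,\Phi)$ to
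\begin{equation}\label{E:mc}
 (\ast,\ d+\hat A,\ F_A+\hat\Phi),
\end{equation}
where $F_A$ is the sum of the terms $U_{k+2}(A,A,\nu\pi,\ldots,\nu\pi)$ with the usual coefficients. In each form degree all but boundedly many arguments of $U_k$ equal $\nu\pi$. We may therefore allow $\Phi$, and the one-forms $\eta$ below, to have a pole at $\nu=0$.

\begin{lemma}\label{L:gauge}
Let $D_i=d+A_i$, $i=1,2$, be flat connections preserving the same family $\pi$. Assume that
\begin{equation}\label{E:classical}
 A_2=A_1+X_h,\qquad D_1h+\tfrac12\{h,h\}=-\omega_0
\end{equation}
for an $\O$-valued one-form $h$ and a scalar two-form $\omega_0$. Put $\hat D_i=d+\hat A_i$, $F_i=F_{A_i}$, and $\eta=\hat h/\nu$. Then
\begin{equation}\label{E:quantum}
 \hat D_2=\hat D_1+\ad\eta,\qquad F_1+\hat D_1\eta+\eta\ast\eta=F_2-\frac{\omega_0}{\nu}.
\end{equation}
\end{lemma}
\begin{proof}
A function-valued one-form $\eta$ has degree zero in both differential graded Lie algebras. The gauge flows which it generates fix $\pi$ and $\ast$ and are given by
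\[
 \dot D=\nu X_\eta,\ \ \dot\Phi=D\eta,\qquad\text{and}\qquad \dot{\hat D}=\ad\eta,\ \ \dot F=\hat D\eta.
\]
The trajectory of $h/\nu$ starting at $(\nu\pi,D_1,0)$ is
\[
 m_\tau=\Bigl(\nu\pi,\ D_1+\tau X_h,\ \nu^{-1}\bigl(\tau D_1h+\tfrac12\tau^2\{h,h\}\bigr)\Bigr).
\]
It ends at $m_1=(\nu\pi,D_2,-\omega_0/\nu)$. Since $U$ is an $L_\infty$-morphism, the image of $m_\tau$ is a gauge trajectory with the generator
\[
 \sum_{k\ge0}\frac1{k!}\,U_{k+1}(h/\nu,m_\tau,\ldots,m_\tau).
\]
This element has total degree zero, so its form degree is at most one. Hence only the component $\nu\pi$ of $m_\tau$ contributes, and the generator is $\hat h/\nu$ for all $\tau$. Integrating the quantum flow from $0$ to $1$ and using (\ref{E:mc}) and $\hat1=1$, we get (\ref{E:quantum}).
\end{proof}

Now let $M$ be a Poisson manifold of dimension $n$, and let $M^\coor$ be the space of infinite jets at zero of local diffeomorphisms $\varphi:\R^n\to M$. We treat such spaces of jets by means of finite-dimensional families. A family is smooth if all its Taylor coefficients are smooth, and a differential form is a rule which assigns a form to each smooth family, compatibly with pull-backs. A form is called basic if it is $G$-equivariant and horizontal with respect to the action of $G$ by linear changes of $y$.

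On $M^\coor$ we have the family $\pi=\varphi^*\pi_M$ and the flat connection $D=d+A$ with $A=-\varphi^{-1}d\varphi$, for which the Taylor expansions $\varphi^*f$ are flat. The associated $\O$-bundle on $M^\coor/G$ is the pull-back of the bundle of infinite jets of functions on $M$, with its canonical connection. The choice of a section of $M^\coor/G\to M$ turns this space into a bundle of vector spaces. By the homotopy formula and the formal Poincar\'e lemma, the $D$-cohomology of basic $\O$-valued forms is $C^\infty(M)$, concentrated in degree zero. The same holds after restriction to a section.

By (K1), $\hat D=d+\hat A$ preserves basic forms and $F=F_A$ is basic. There is a basic $\A$-valued one-form $\gamma$ such that
\begin{equation}\label{E:gamma}
 F+\hat D\gamma+\gamma\ast\gamma=0.
\end{equation}
Indeed, if (\ref{E:gamma}) holds modulo $\nu^k$, then the coefficient at $\nu^k$ of its left-hand side is $D$-closed by the Bianchi identity, hence exact. The connection
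\[
 \DD=\hat D+\ad\gamma
\]
is flat. Solving $\DD a=0$ order by order, we obtain an isomorphism $f\mapsto\tilde f=\varphi^*f+O(\nu)$ of $C^\infty(M)[[\nu]]$ onto the algebra of equivariant flat sections. The coefficients of $\tilde f$ are differential operators applied to $f$, and $\tilde1=1$. This gives a star product on $M$.

Restriction to a section of $M^\coor/G$ is bijective on flat sections and yields the construction of \cite{CFT}. As the first cohomology vanishes, any two solutions of (\ref{E:gamma}) are gauge equivalent, both on $M^\coor$ and along a section. So the equivalence class of the star product does not depend on the choices. We call the members of this class the {\it Kontsevich star products} of $M$.

We will need one example. On $M\times\R^{2k}$, with the constant symplectic structure on the second factor, take the product of a section for $M$ and the section given by linear coordinates. As in Lemma \ref{L:split}, the vertices carrying the constant bivector do not contribute to $\hat A$ or $F$. By (K2), the constant vector fields along $\R^{2k}$ contribute only through $U_1$. Thus we can take $\gamma$ from $M$, and we find that the tensor product of a Kontsevich star product of $M$ and the Moyal product is a Kontsevich star product of $M\times\R^{2k}$.

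\section{Formal Lagrangian Bisections}

In this and the next section we consider a dual pair with $\dim M_1=\dim M_2=n$. We normalize the symplectic form by $\omega(X_f,X_g)=\{f,g\}$, so that $\omega(Y,X_f)=Yf$. The subbundles $\ker ds$ and $\ker dt$ are the symplectic orthogonal complements of each other.

Denote by $Q$ the space of infinite jets at zero of mappings $\lambda:\R^n\to\Sigma$ such that
\[
 \lambda^*\omega=0,\qquad s\lambda\in M_1^\coor,\qquad t\lambda\in M_2^\coor.
\]
Let $Q_g$ be the fibre of the projection $\lambda\mapsto\lambda(0)$ over $g\in\Sigma$, and let $\omega_0$ be the pull-back of $\omega$ by this projection. The objects of Section \ref{S:kont} for $M_1$ and $M_2$, pulled back to $Q$ by $\lambda\mapsto s\lambda$ and $\lambda\mapsto t\lambda$, will carry the subscripts $1$ and $2$.

A tangent vector $u$ to $Q$ gives a formal vector field $\lambda_u$ along $\lambda$. Since $\lambda^*\omega=0$ on all of $Q$, the one-form $Y\mapsto\omega(\lambda_*Y,\lambda_u)$ in the variables $y$ is closed. We define a basic $\O$-valued one-form $h$ on $Q$ by
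\begin{equation}\label{E:h}
 Yh_u=\omega(\lambda_*Y,\lambda_u),\qquad h_u|_{y=0}=0.
\end{equation}

\begin{lemma}\label{L:h}
The families of Poisson structures $\pi_1$ and $\pi_2$ on $Q$ coincide, and $A_1,A_2,h,\omega_0$ satisfy (\ref{E:classical}).
\end{lemma}
\begin{proof}
For $f\in\O$ let $f^s$ and $f^t$ be the formal functions on $\Sigma$ which are pulled back from $M_1$ and $M_2$, respectively, and restrict to $f$ on $\lambda$. The ideal of a Lagrangian submanifold is closed under the Poisson bracket. Hence
\[
 0=\lambda^*\{f^s-f^t,\,g^s-g^t\}=\{f,g\}_1-\{f,g\}_2.
\]

By (\ref{E:h}), the difference $\lambda_u-X_{h_u^s}$ is orthogonal, and therefore tangent, to $\lambda$. We write
\[
 \lambda_u=X_{h_u^s}+\lambda_*w_u.
\]
Applying $dt$ and $ds$, we get $A_2(u)=-w_u$ and $A_1(u)=-X_{h_u}-w_u$. This is the first equation in (\ref{E:classical}). For commuting vector fields $u,v$ on a family it follows that
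\begin{align*}
 \omega(\lambda_u,\lambda_v)&=\{h_u,h_v\}+w_uh_v-w_vh_u\\
 &=-\{h_u,h_v\}-A_1(u)h_v+A_1(v)h_u.
\end{align*}
On the other hand, $d\omega=0$ and (\ref{E:h}) show that $\omega(\lambda_u,\lambda_v)-uh_v+vh_u$ does not depend on $y$. Its value at $y=0$ is $\omega_0(u,v)$. Comparing the two expressions we obtain the second equation.
\end{proof}

Next we describe the fibres of $Q$. Let $P_g$ be the set of Lagrangian subspaces of $T_g\Sigma$ transversal to $K=\ker d_gs$. Such subspaces are also transversal to $K^\perp=\ker d_gt$. In a Darboux chart $V\subset\Sigma$, the formula
\[
 \lambda^\epsilon(y)=\lambda(0)+\epsilon^{-1}\bigl(\lambda(\epsilon y)-\lambda(0)\bigr),\qquad 0\le\epsilon\le1,
\]
gives a fibre-preserving deformation retraction of $(Q|_V)/G$ onto $\bigcup_{g\in V}P_g$. The latter is an open subset of the product of $V$ and the Lagrangian Grassmannian. Translating $\lambda$ in the chart, we get a local section of $Q\to\Sigma$ through any given $\lambda$. We also see that a path in $Q_g$ extends to a smooth family of paths in the nearby fibres, with prescribed smooth families of endpoints.

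Suppose that the Poisson structure of $M_1$ does not vanish at $s(g)$. By the splitting theorem \cite{W1}, we can reparametrize any $\lambda\in Q_g$ so that
\begin{equation}\label{E:splitting}
 \pi=\p_1\wedge\p_2+\pi',\qquad \{y^1,y^2\}=1,
\end{equation}
where $\pi'$ involves only $y^3,\ldots,y^n$. Put $H=\frac12\bigl((y^1)^2+(y^2)^2\bigr)$. The functions $(y^1)^s,(y^2)^s$ are part of a Darboux chart on $\Sigma$ centered at $g$. So the flow of $X_{H^s}$ fixes $g$ and has period $2\pi$. Applying it to $\lambda$, we get a loop $\lambda_\tau$ in $Q_g$, which we call the rotation loop.

\begin{lemma}\label{L:fibre}
The space $Q_g/G$ is nonempty and path connected. It is simply connected if the Poisson structure vanishes at $s(g)$. Otherwise its fundamental group is generated by the rotation loop.
\end{lemma}
\begin{proof}
It suffices to consider $P_g$. The space $N=K\cap K^\perp$ is isotropic, and
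\[
 N^\perp/N=K^\perp/N\oplus K/N.
\]
Both summands are symplectic of dimension $2r$, the rank of the Poisson structure at $s(g)$. Under symplectic reduction, the Lagrangian subspaces meeting $N$ trivially form a bundle with contractible fibres over the Lagrangian Grassmannian of $N^\perp/N$. Such a subspace belongs to $P_g$ exactly when its reduction is the graph of an antisymplectic isomorphism $K^\perp/N\to K/N$. Thus $P_g$ is homotopy equivalent to $Sp(2r,\R)$. The linearized flow of $X_{H^s}$ rotates one symplectic plane in $K^\perp$ and fixes its orthogonal complement, which contains $K$. One full turn generates $\pi_1(Sp(2r,\R))$.
\end{proof}

\section{The Fedosov Connection}

By Lemma \ref{L:h}, the star products on $\A$ coming from $M_1$ and from $M_2$ are the same at each point of $Q$. We denote by $L_a$ and $R_a$ the operators of left and right star multiplication by $a\in\A$. Put
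\begin{equation}\label{E:beta}
 \beta=\frac{\hat h}{\nu}+\gamma_2-\gamma_1.
\end{equation}
Then $\DD_2=\DD_1+\ad\beta$ by Lemmas \ref{L:gauge} and \ref{L:h}. We introduce a connection on the trivial bundle $Q\times\A$, with $\nu$ inverted, by the formula
\begin{equation}\label{E:nabla}
 \nabla=\DD_1-R_\beta=\DD_2-L_\beta.
\end{equation}

\begin{proposition}\label{P:curv}
The connection $\nabla$ satisfies
\[
 [\nabla,L_a]=L_{\DD_1a},\qquad [\nabla,R_a]=R_{\DD_2a},\qquad \nabla^2=\frac{\omega_0}{\nu}.
\]
\end{proposition}
\begin{proof}
The first two identities follow from the two expressions in (\ref{E:nabla}). The first expression also gives $\nabla^2=-R_{\DD_1\beta+\beta\ast\beta}$. For a one-form $\alpha$ set $C(\alpha)=F_1+\hat D_1\alpha+\alpha\ast\alpha$. Then
\[
 C(\alpha+\alpha')=C(\alpha)+(\hat D_1+\ad\alpha)\alpha'+\alpha'\ast\alpha'.
\]
We apply this to the two decompositions $\gamma_1+\beta=\eta+\gamma_2$, where $\eta=\hat h/\nu$. Using (\ref{E:gamma}) and (\ref{E:quantum}), we get
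\[
 \DD_1\beta+\beta\ast\beta=F_2-\frac{\omega_0}{\nu}+\hat D_2\gamma_2+\gamma_2\ast\gamma_2=-\frac{\omega_0}{\nu}.\qedhere
\]
\end{proof}

Let $\W$ be the algebra of operators $\sum_r\nu^rP_r$ on $\A$, where $P_r$ is a differential operator of order at most $r$ with coefficients in $\O$. This is the formal Weyl algebra with generators $y^i$ and $\xi_i=\nu\p_i$. We filter it by the degrees $\deg y^i=\deg\xi_i=1$ and $\deg\nu=2$. The quotient $\W/\nu\W=\R[[y,\xi]]$ carries the standard Poisson bracket. The constant term of $w\in\W$ is the element $(w1)|_{y=0}$ of $\R[[\nu]]$.

An aerial vertex sends at most one edge to a given ground vertex. Therefore $L_a$, $R_a$, and $\nu\hat v$ belong to $\W$ for every $a\in\A$ and every vector field $v$. Writing $\nabla=d+\theta$, we have
\[
 \theta=\hat A_1+L_{\gamma_1}-R_{\gamma_2}-\nu^{-1}R_{\hat h},
\]
so that $\nu\theta$ takes values in $\W$. Since the curvature of $\nabla$ is scalar,
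\[
 \nabla^\W=d+\ad\theta
\]
is a flat connection on $Q\times\W$ acting by derivations. It is $G$-equivariant. By (K1), and because $h$ and $\gamma_i$ are basic, parallel transport along the $G$-orbits is given by the action of $G$.

The reduction of $\nu\theta$ modulo $\nu$ vanishes at $y=\xi=0$, because $h|_{y=0}=0$. Let $\ell$ be its linear part in $y,\xi$. Multiplying the equation $d\theta+\theta\wedge\theta=\omega_0/\nu$ by $\nu$ and then setting $\nu=y=\xi=0$, we find that
\begin{equation}\label{E:ell}
 \{\ell(u),\ell(v)\}=\omega_0(u,v).
\end{equation}
Consequently, along any local section of $Q\to\Sigma$ the form $\ell$ is a symplectic isomorphism of $T_g\Sigma$ onto the span of $y^i,\xi_i$. It then follows from (\ref{E:ell}) that $\ell$ vanishes on the vectors tangent to the fibres $Q_g$.

\begin{lemma}\label{L:local}
Let $\sigma:V\to Q$ be a local section. Taking the constant term identifies the flat sections of $\sigma^*\nabla^\W$ with $C^\infty(V)[[\nu]]$ and defines a star product on $(V,\omega)$. The coefficients of a flat section are differential operators applied to its constant term. Evaluation at $g\in V$ identifies the algebra of Taylor series at $g$ of formal functions with $\W$.
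\end{lemma}
\begin{proof}
We have $\sigma^*\nabla^\W=-\delta+\nabla'$, where $\delta=-\nu^{-1}\ad\ell$ lowers the degree by one and $\nabla'$ preserves the filtration. Since $\ell$ is an isomorphism, $\delta$ is the Koszul differential in the variables $y,\xi$. Fedosov's recursion \cite{F},
\[
 w=f+\delta^{-1}\nabla'w,
\]
then gives the unique flat section $w$ with constant term $f$. Its coefficients are differential operators in $f$. On the associated graded spaces, $f\mapsto w(g)$ is the linear change of variables given by $\ell$, which proves the last claim. Modulo $\nu$, the linear part of $w$ is $-\ell(X_f)$. By (\ref{E:ell}), the commutator of the induced product is therefore $\nu\{\cdot,\cdot\}$ modulo $\nu^2$.
\end{proof}

Along a fibre $Q_g$ we have $\ell=0$, so $\nabla^\W$ preserves the filtration there. Parallel transport along paths in $Q_g$ is thus defined, by solving linear differential equations in the finite-dimensional quotients of $\W$. It is an automorphism of the filtered algebra $\W$ and depends only on the homotopy class of the path.

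\begin{lemma}\label{L:holonomy}
The flat connection induced by $\nabla^\W$ on the associated bundle over $Q_g/G$ has trivial holonomy.
\end{lemma}
\begin{proof}
By Lemma \ref{L:fibre} it is enough to consider the rotation loop. Along it $t\lambda_\tau$ is constant, so $\DD_2=d$. The coordinate system $s\lambda_\tau$ moves in a $G$-orbit, so $\gamma_1=0$. The Poisson structure remains equal to (\ref{E:splitting}), and $h=H\,d\tau$ by (\ref{E:h}). Lemma \ref{L:split} gives $\hat H=H$, whence
\[
 \nabla=d-\nu^{-1}L_H\,d\tau,\qquad L_H=\tfrac12\bigl(L_{y^1}^2+L_{y^2}^2\bigr).
\]
By the same lemma, $L_{y^1}$ and $L_{y^2}$ are linear in the generators of $\W$, and their commutator is $\nu$. On the span of the generators, the flow of $\nu^{-1}\ad L_H$ rotates the plane of these two elements with period $2\pi$ and fixes the symplectic complement of that plane. So the holonomy fixes all the generators of $\W$.
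\end{proof}

For an open set $V\subset\Sigma$, let $\B(V)$ be the algebra of $G$-equivariant flat sections of $\nabla^\W$ over $Q|_V$.

\begin{proposition}\label{P:descent}
For every local section $\sigma:V\to Q$, restriction to $\sigma$ is an isomorphism of $\B(V)$ onto the algebra of flat sections of $\sigma^*\nabla^\W$. The sheaf $\B$ is isomorphic to the sheaf of formal functions on $\Sigma$ with a star product.
\end{proposition}
\begin{proof}
Let $w$ be flat along $\sigma$. We extend it to each $Q_g$ by equivariance and parallel transport. By Lemmas \ref{L:fibre} and \ref{L:holonomy}, this extension is well defined and is the only possible one. Given a smooth family $\lambda_x$ in $Q|_V$, we can locally choose paths in the fibres, with parameter $\tau$, which join $G$-translates of $\sigma$ to $\lambda_x$ and depend smoothly on $x$. So the extension is smooth. Since $\nabla^\W_\tau w=0$ and the connection is flat, we have $\nabla^\W_\tau\nabla^\W_xw=0$. As $\nabla^\W_xw$ vanishes at $\tau=0$, it vanishes identically. This proves the first claim.

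Cover $\Sigma$ by domains of sections $\sigma_\alpha$, and let $\kappa_\alpha$ be the operation of taking the constant term along $\sigma_\alpha$. Parallel transport from $\sigma_\alpha(g)$ to $\sigma_\beta(g)$ is a filtered algebra automorphism which depends smoothly on $g$. Hence, by Lemma \ref{L:local}, $\kappa_\beta\kappa_\alpha^{-1}$ is a formal differential operator equal to the identity modulo $\nu$. For a subordinate partition of unity $\rho_\alpha$, the mapping $\kappa=\sum\rho_\alpha\kappa_\alpha$ differs locally from each $\kappa_\alpha$ by such an operator. It is the required isomorphism.
\end{proof}

\section{Quantization of Dual Pairs}

We now allow $M_1$ and $M_2$ to have arbitrary dimensions.

\begin{theorem}\label{T:pair}
Let $M_1\stackrel{s}{\leftarrow}\Sigma\stackrel{t}{\to}M_2$ be a dual pair, and let $\ast_1$ and $\ast_2$ be Kontsevich star products of $M_1$ and $M_2$. Then there are a star product $\ast$ on $\Sigma$ and unital mappings
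\[
 S=s^*+\nu S_1+\ldots,\qquad T=t^*+\nu T_1+\ldots,
\]
where $S_k$ and $T_k$ are differential operators along $s$ and $t$, such that
\begin{gather*}
 S(f\ast_1f')=Sf\ast Sf',\qquad T(g\ast_2g')=Tg'\ast Tg,\\
 Sf\ast Tg=Tg\ast Sf
\end{gather*}
for all formal functions $f,f'$ on $M_1$ and $g,g'$ on $M_2$. If $s$ and $t$ are surjective and have connected fibres, then $S$ and $T$ are injective and their images are the commutants of each other.
\end{theorem}
\begin{proof}
Composing $S$ and $T$ with equivalences, we may assume that $\ast_1$ and $\ast_2$ are the star products constructed in Section \ref{S:kont}. Suppose first that $\dim M_1=\dim M_2$. We put
\begin{equation}\label{E:ST}
 (Sf)(\lambda)=L_{\tilde f(s\lambda)},\qquad (Tg)(\lambda)=R_{\tilde g(t\lambda)}.
\end{equation}
These sections are equivariant, and they are flat by Proposition \ref{P:curv}. So they belong to $\B(\Sigma)$, which is a star algebra by Proposition \ref{P:descent}. The three identities express the associativity of $\A$. The constant terms of $L_a$ and $R_a$ are both equal to $a|_{y=0}$. This shows that $S$ and $T$ have the stated form.

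In general the difference of the dimensions is even, because $\dim\Sigma$ is even. The two cases being symmetric, let $\dim M_2=\dim M_1+2k$. We apply the above to the dual pair
\[
 M_1\times\R^{2k}\longleftarrow\Sigma\times\R^{2k}\longrightarrow M_2,
\]
using on $M_1\times\R^{2k}$ the tensor product of $\ast_1$ and the Moyal product. Denote the resulting mappings by $S',T'$ and the linear coordinates on $\R^{2k}$ by $z^j$. The commutators of the elements $S'z^j$ are constants, so the derivations $\nu^{-1}\ad S'z^j$ commute. Suitable linear combinations of them have the form $\p/\p z^j+O(\nu)$.

By the Poincar\'e lemma, applied order by order, restriction to $z=0$ maps the joint kernel of these derivations bijectively onto $C^\infty(\Sigma)[[\nu]]$. The same recursion expresses all the $z$-derivatives at $z=0$ of an element of the kernel by formal differential operators applied to its restriction. The joint kernel is a subalgebra, and therefore it defines a star product on $\Sigma$. It contains $S'f$ for every function $f$ on $M_1$, as well as the image of $T'$. Restricting these elements to $z=0$, we obtain $S$ and $T$.

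Finally, let $s$ and $t$ be surjective with connected fibres. Then $S$ and $T$ are injective modulo $\nu$, hence injective. If $b=b_0+\nu b_1+\ldots$ commutes with the image of $S$, then $\{s^*f,b_0\}=0$ for all $f$. The vector fields $X_{s^*f}$ span $\ker dt$, so $b_0=t^*g_0$ for some $g_0$. The element $(b-Tg_0)/\nu$ again commutes with the image of $S$. Continuing in this way, we see that $b$ lies in the image of $T$. The other commutant is treated in the same way.
\end{proof}

{\it Remark.} Theorem \ref{T:pair} applies in particular to every Morita equivalence of Poisson manifolds. The star products on $M_1$ and $M_2$ cannot be prescribed arbitrarily. For example, take $\R^2\leftarrow T^*\R^2\to\R^2$ and suppose that $\ast_2$ is the pointwise product. Then the image of $T$ lies in its own commutant, which is the image of $S$. The two images agree modulo $\nu$ and hence coincide, so $\ast_1$ must be commutative. This rules out, for instance, the Moyal product with parameter $\nu^2$.

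\section{Quantization of Symplectic Groupoids}

Let $\Sigma$ be a symplectic groupoid over $M$ with unit mapping $e$ and multiplication $m$. Our convention is that $g_1g_2$ is defined when $t(g_1)=s(g_2)$, and that $s$ is Poisson. Let $\Sigma^{(k)}\subset\Sigma^k$ be the closed submanifold of composable $k$-tuples. We carry out the construction above with the same form $\gamma$ on both copies of $M$. We obtain star algebras
\[
 \mathsf A=C^\infty(M)[[\nu]],\qquad \mathsf B=C^\infty(\Sigma)[[\nu]]
\]
and the mappings $S,T:\mathsf A\to\mathsf B$ given by (\ref{E:ST}). From now on we omit the sign of the product in $\mathsf B$.

We need completed tensor products over $\mathsf A$. Let $\mathsf B_k=C^\infty(\Sigma^k)[[\nu]]$, with the $k$-th tensor power of the star product. For $a\in\mathsf A$ and $1\le j<k$ put
\[
 c_j(a)=(Ta)_j-(Sa)_{j+1},
\]
where the subscript indicates the factor. Let $I_k\subset\mathsf B_k$ consist of the elements whose Taylor series at each point of $\Sigma^{(k)}$ lies in the right ideal generated by the Taylor series of the $c_j(a)$. We set
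\[
 \mathsf B^{(k)}=\mathsf B_k/I_k.
\]
This is the completed version of $\mathsf B\otimes_{\mathsf A}\cdots\otimes_{\mathsf A}\mathsf B$. The elements of $\mathsf B^{(2)}$ annihilated by right multiplication by all the $c_1(a)$ form an algebra, with the product induced from $\mathsf B_2$. It is the Takeuchi product $\mathsf B\times_{\mathsf A}\mathsf B$.

We first study the fibrewise counterpart of these spaces. Fix a Poisson structure on $\O$. Let $\mu_k(a_1,\ldots,a_k)=a_1\ast\cdots\ast a_k$, and let $\W_k$ be the completed $k$-th tensor power of $\W$ over $\R[[\nu]]$. Denote by $\N_k=\mu_k\W_k$ the space of $k$-differential operators of the form $\mu_k\circ w$ with $w\in\W_k$.

\begin{lemma}\label{L:tensor}
The kernel of the mapping $\W_k\to\N_k$ is the right ideal generated by the elements $(R_a)_j-(L_a)_{j+1}$, $a\in\A$. The space $\N_k$ is stable under composition on the left with $\W$.
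\end{lemma}
\begin{proof}
Define the symbol of a $k$-differential operator $b$ by
\[
 e^{-(p_1+\cdots+p_k)\cdot y}\,b(e^{p_1\cdot y},\ldots,e^{p_k\cdot y}).
\]
We claim that the symbol of $\mu_k$ is $\exp\sum_{r\ge1}\nu^rf_r(y,p)$, where $f_r$ is a polynomial in $p$ of degree at most $r+1$. For $k=2$ this follows from (K2), as in \cite{CDF}, since a graph with $r$ aerial vertices and connected aerial part has at most $r+1$ edges ending on the ground. The property is preserved under composition of operators. Indeed, by the Leibniz rule the logarithm of the symbol of a composition is a sum over connected graphs, with vertices $f_{r_1},\ldots,f_{r_q}$ and at least $q-1$ edges. Each edge removes one power of $p$, so the degree is at most $\sum r_i+1$.

Putting $\xi_j=\nu p_j$, we can thus write the symbol of $\mu_k$ as $e^{\Psi/\nu}$, where $\Psi\in\R[[y,\xi_1,\ldots,\xi_k,\nu]]$ and $\Psi_0=\Psi|_{\nu=0}$ is at least quadratic in $\xi$. Let $\N'$ be the space of operators with symbols $\chi e^{\Psi/\nu}$, where $\chi\in\R[[y,\xi,\nu]]$. Composition on the right with the generators $y_j,\xi_j$ of $\W_k$, and on the left with the generators $y,\nu\p$ of $\W$, acts on $\chi$ by
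\[
 y+\p_{\xi_j}\Psi+\nu\p_{\xi_j},\qquad \xi_j,\qquad y,\qquad \textstyle\sum_j\xi_j+\p_y\Psi+\nu\p_y,
\]
respectively. These operators raise the filtration. Hence $\N'$ is stable under both algebras, and $\N_k\subset\N'$.

Modulo $\nu$, the mapping $\W_k\to\N'$ is the surjective ring homomorphism
\[
 y_j\mapsto y+\p_{\xi_j}\Psi_0,\qquad \xi_j\mapsto\xi_j.
\]
Its kernel is the ideal of a smooth formal subvariety of codimension $(k-1)n$. By associativity, the elements $(R_a)_j-(L_a)_{j+1}$ are annihilated by $\mu_k$. For $a=y^1,\ldots,y^n$ their reductions have independent linear parts, so they generate that ideal. Since $\N'$ is $\nu$-adically complete and has no $\nu$-torsion, induction on the order in $\nu$ shows that $\N_k=\N'$ and that the kernel is as stated.
\end{proof}

Let $Q^{(k)}\subset Q^k$ be defined by the equations $t\lambda_j=s\lambda_{j+1}$. After reparametrizing, any local sections of $Q$ give local sections of $Q^{(k)}\to\Sigma^{(k)}$. The fibres of $Q^{(k)}/G$ over $\Sigma^{(k)}$ are connected by Lemma \ref{L:fibre}. At a point of $Q^{(k)}$ all the $\lambda_j$ determine the same star product on $\A$.

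The form $\omega$ is multiplicative. Therefore the pointwise product $\lambda_1\lambda_2$ of $(\lambda_1,\lambda_2)\in Q^{(2)}$ belongs to $Q$, and (\ref{E:h}) gives, with obvious notation,
\[
 h^{\lambda_1\lambda_2}=h^{\lambda_1}+h^{\lambda_2}.
\]
The mapping $h\mapsto\hat h$ is linear, so the form $\beta$ in (\ref{E:beta}) is additive as well. We get from (\ref{E:nabla}) that
\begin{equation}\label{E:mult}
 \nabla^{\lambda_1\lambda_2}(a\ast a')=\nabla^{\lambda_1}a\ast a'+a\ast\nabla^{\lambda_2}a'.
\end{equation}
Along the unit bisections $e\varphi$, $\varphi\in M^\coor$, we have $h=0$ and $\beta=0$, so that $\nabla=\DD$ there.

Consider sections of the bundle $\N_k$ over $Q^{(k)}$, smoothness being that of the coefficients of $\chi$. We call a section flat if it intertwines the tensor product of the connections $\nabla^{\lambda_j}$ with $\nabla^{\lambda_1\cdots\lambda_k}$. By (\ref{E:mult}), $\mu_k$ is flat. Let $\mathsf N_k$ be the space of equivariant flat sections. The identification of $\mathsf B$ with $\B(\Sigma)$ is given by differential operators. Its tensor power therefore assigns to each $w\in\mathsf B_k$ a flat section $\tilde w$ of $\W_k$ over $Q^k$.

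\begin{lemma}\label{L:N}
The mapping $w\mapsto\mu_k\tilde w$ induces an isomorphism $\mathsf B^{(k)}\to\mathsf N_k$. The module $\mathsf B^{(k)}$ has no $\nu$-torsion, and its reduction modulo $\nu$ is $C^\infty(\Sigma^{(k)})$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:local}, evaluation of $\tilde w$ at a point of $Q^k$ identifies Taylor series on $\Sigma^k$ with $\W_k$. The values $\tilde a(\varphi)$, $a\in\mathsf A$, exhaust $\A$ by Borel's lemma. Thus Lemma \ref{L:tensor} shows that the kernel of our mapping is $I_k$.

Modulo $\nu$, the bundle $\W_k$ with its connection is the pull-back of the jet bundle of $\Sigma^k$. The reductions of the $c_j(a)$ generate the ideal of $\Sigma^{(k)}$. Hence $\N_k/\nu\N_k$ with its connection is the pull-back of the jet bundle of $\Sigma^{(k)}$. The fibres of $Q^{(k)}/G$ being connected, the reduction of any $b\in\mathsf N_k$ is the jet of a smooth function on $\Sigma^{(k)}$. Extend this function to $w_0\in C^\infty(\Sigma^k)$. Then $(b-\mu_k\tilde w_0)/\nu$ belongs to $\mathsf N_k$, and we repeat the argument. This proves surjectivity and the remaining claims.
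\end{proof}

We now regard $b\in\mathsf B$ as a flat section of $\W$ and define
\begin{equation}\label{E:Delta}
 (\Delta b)(\lambda_1,\lambda_2)=b(\lambda_1\lambda_2)\circ\mu_2,\qquad \widetilde{\varepsilon b}\,(\varphi)=b(e\varphi)1.
\end{equation}
The first expression takes values in $\N_2$ by Lemma \ref{L:tensor} and is flat by (\ref{E:mult}). So $\Delta b\in\mathsf B^{(2)}$. The second expression is $\DD$-flat, so $\varepsilon b\in\mathsf A$. In the same way, for $b\in\mathsf N_2$ the formulas
\[
 b(\lambda_1\lambda_2,\lambda_3)\circ(\mu_2\otimes1)\qquad\text{and}\qquad b(es\lambda,\lambda)(1,\cdot)
\]
define mappings $\Delta\otimes1:\mathsf B^{(2)}\to\mathsf B^{(3)}$ and $\varepsilon\otimes1:\mathsf B^{(2)}\to\mathsf B$. They send $b\otimes b'$ to $\Delta b\otimes b'$ and $S(\varepsilon b)b'$, respectively, and they are continuous on Taylor series. Their mirror images define $1\otimes\Delta$ and $1\otimes\varepsilon$, the latter sending $b\otimes b'$ to $T(\varepsilon b')b$. We arrive at the following theorem.

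\begin{theorem}\label{T:groupoid}
Let $\Sigma$ be a symplectic groupoid over $M$, and let $\mathsf A$ be the Kontsevich star algebra of $M$. Then the star algebra $\mathsf B$ of $\Sigma$, with the mappings $S,T,\Delta,\varepsilon$, is a bialgebroid over $\mathsf A$ with respect to the completed tensor products. That is, $S$ and $T$ are as in Theorem \ref{T:pair}, and the following statements hold.
\begin{enumerate}
\item The mapping $\Delta$ is a unital algebra homomorphism from $\mathsf B$ to $\mathsf B\times_{\mathsf A}\mathsf B$, with $\Delta(Sa)=Sa\otimes1$ and $\Delta(Ta)=1\otimes Ta$.
\item We have $(\Delta\otimes1)\Delta=(1\otimes\Delta)\Delta$ and $(\varepsilon\otimes1)\Delta=(1\otimes\varepsilon)\Delta=\mathrm{id}$.
\item We have $\varepsilon(1)=1$, $\varepsilon(Sa\,Ta'\,b)=a\ast\varepsilon b\ast a'$, and
\[
 \varepsilon(bb')=\varepsilon\bigl(b\,S(\varepsilon b')\bigr)=\varepsilon\bigl(b\,T(\varepsilon b')\bigr).
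\]
\end{enumerate}
Modulo $\nu$, the mappings $S,T,\Delta,\varepsilon$ are the pull-backs $s^*,t^*,m^*,e^*$.
\end{theorem}
\begin{proof}
By Lemma \ref{L:N}, each identity can be checked pointwise, as an identity between operators on the algebra $\A$. Since $\mu_2$ annihilates $R_a\otimes1-1\otimes L_a$, the element $\Delta b$ lies in the Takeuchi product. If $b\mu_2=\mu_2w$ and $b'\mu_2=\mu_2w'$, then $bb'\mu_2=\mu_2ww'$. Together with the equalities $L_a\mu_2=\mu_2(L_a\otimes1)$ and $R_a\mu_2=\mu_2(1\otimes R_a)$, this proves (1).

Both sides of the coassociativity identity take $b$ to $b(\lambda_1\lambda_2\lambda_3)\circ\mu_3$. The counit identities hold because $(es\lambda)\lambda=\lambda=\lambda(et\lambda)$ and $1$ is the unit of $\A$. This proves (2). Statement (3) follows from (\ref{E:ST}), (\ref{E:Delta}), and $L_a1=R_a1=a$.

Finally, the reduction of an element of $\mathsf N_k$ modulo $\nu$ is obtained by applying it to $(1,\ldots,1)$ and setting $y=\nu=0$. By (\ref{E:Delta}), the reductions of $\Delta$ and $\varepsilon$ are therefore $m^*$ and $e^*$.
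\end{proof}

{\it Remark.} By (3), the formula $b\cdot a=\varepsilon(b\,Sa)$ makes $\mathsf A$ a $\mathsf B$-module supported on the unit space. The elements $Sa$ and $Ta$ act on it by left and right star multiplication. These are the operators whose symbols define the formal symplectic groupoid of $\mathsf A$ in \cite{K1}. Theorem \ref{T:groupoid} shows that, for Kontsevich's star product, they extend from the formal neighborhood of the unit space to every symplectic groupoid integrating $M$. As in the definition of a quantum groupoid in \cite{X3}, we do not consider an antipode.

\end{document}
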